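\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OK}{\mathcal O_K}
\newcommand{\Kb}{\overline K}
\newcommand{\p}{\mathfrak p}
\newcommand{\z}{\mathfrak z}
\newcommand{\ff}{\mathfrak f}
\newcommand{\dd}{\mathfrak d}
\newcommand{\bp}{\mathbf p}
\newcommand{\ba}{\mathbf a}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\GL}{GL}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Conics, secants and rational points of bounded height on cubic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
On a non-ruled cubic surface over a number field, any $N$ smooth conics carry $O(B^\epsilon(B+N))$ rational points of height at most $B$, uniformly in the surface. This is optimal up to $B^\epsilon$. It lowers Liu's exponent $1+5\sqrt3/16$ for the conic contribution to an auxiliary intersection to $1$. For a smooth cubic surface containing a rational line we also treat all conics at once, and show that there are $O(B^{10/7+\epsilon})$ rational points outside the lines. The same bound follows for all smooth quartic del Pezzo surfaces. The previous unconditional exponents in these two problems were $12/7$ and $3/2$.
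\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This article concerns the rational points of bounded height that lie on conics in a cubic surface. For a finite collection of conics we obtain the optimal estimate, uniformly in the surface. For a smooth surface we also bound the points on all its conics together.

Let $K$ be a number field of degree $d$. For a place $v$, let $|\cdot|_v$ extend the usual absolute value of $\Q_v$, and put $d_v=[K_v:\Q_v]$. For $V\subset\PP^n_K$ and $B\ge2$ we set
\[
H([x_0:\cdots:x_n])=\prod_v\max_i|x_i|_v^{d_v},\qquad S(V;B)=\{P\in V(K)\mid H(P)\le B\}.
\]
A cubic surface is called \emph{non-ruled} if it is geometrically integral and is not swept out by lines over $\Kb$.

\subsection{History}
\subsubsection{}
Let $U$ be the complement of the lines in a smooth cubic surface. Batyrev and Manin \cite{BM} predict that $\#S(U;B)\ll B^{1+\epsilon}$. Over $\Q$, Salberger obtained the exponent $12/7$ for cubic surfaces \cite{Sal15} and $3/2$ for quartic del Pezzo surfaces \cite{Sal23}. Heath-Brown \cite{HB97} and Broberg \cite{Bro} obtained $4/3$ for cubic surfaces with three coplanar rational lines. For the other smooth cubic surfaces, $4/3$ is known under a hypothesis on ranks of elliptic curves \cite{HB98,GH}.

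\subsubsection{}
The global determinant method covers the points of height at most $B$ on a cubic surface by an auxiliary hypersurface of degree $O(B^{\sqrt3/2+\epsilon})$. The conics in the intersection need separate treatment, which Salberger \cite{Sal08,Sal23} based on heights on Hilbert schemes. Using Cayley forms, Liu \cite[Theorem 1.1]{Liu} showed that on a non-ruled surface they contribute $O_{K,\epsilon}(B^{1+5\sqrt3/16+\epsilon})$ points, as in Salberger's work over $\Q$. Huang and Liu \cite[\S4]{HL} give the corresponding bound $B^\epsilon(N+BN^{5/8+\epsilon})$ for any $N$ conics.

\subsection{Bounds for conic contributions}
\subsubsection{}
Our first result removes the factor $N^{5/8}$.
\begin{theo}[Finite collections of conics]\label{thm:finite}
Let $X\subset\PP^3_K$ be a non-ruled cubic surface, and let $\mathcal C$ be a finite set of smooth $K$-conics on $X$. For $B\ge2$ and $\epsilon>0$,
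\[
\sum_{C\in\mathcal C}\#S(C;B)\ll_{K,\epsilon}B^\epsilon(B+\#\mathcal C).
\]
\end{theo}
By B\'ezout's theorem, a hypersurface of degree $\omega$ not containing $X$ contains at most $3\omega/2$ conics of $X$. Hence we obtain the following.
\begin{coro}[Projective conic contribution]\label{cor:aux}
Let $X$ be as above, and take any hypersurface of degree $O(B)$ not containing $X$, for instance the auxiliary hypersurface of \cite[Theorem 1.1]{Liu}. The smooth $K$-conics in its intersection with $X$ carry $O_{K,\epsilon}(B^{1+\epsilon})$ points of $S(X;B)$.
\end{coro}
Both bounds are optimal up to $B^\epsilon$; see Remark \ref{rem:opt}. Bounds of this shape were known for the conics with parameter of bounded height on a \emph{fixed} smooth surface \cite{HB97,Bro,BSJ}. The point here is the uniformity in $X$, singular surfaces included.

\subsubsection{}
If a cubic surface contains a $K$-line, every rational point outside the lines lies on a smooth $K$-conic. The next theorem therefore bounds the contribution of all conics.
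\begin{theo}[Contribution of all conics]\label{thm:all}
Let $X\subset\PP^3_K$ be a smooth cubic surface containing a line defined over $K$, and let $U$ be the complement of its $27$ lines. Then
\[
\#S(U;B)\ll_{X,\epsilon}B^{10/7+\epsilon}.
\]
\end{theo}
\begin{coro}\label{cor:dp4}
A smooth quartic del Pezzo surface $Y\subset\PP^4_K$ has $O_{Y,\epsilon}(B^{10/7+\epsilon})$ rational points of height at most $B$ outside its lines.
\end{coro}
Note that $10/7=1.428\ldots$, while $1+5\sqrt3/16=1.541\ldots$. Theorem \ref{thm:all} is not uniform in $X$, and it falls short of the conjectured exponent $1$.

\subsection{The role of dual forms and secants}
\subsubsection{}
We measure a conic by its dual quadratic form instead of its Cayley form. This gives an intrinsic version of the conic estimates in \cite{HB97,BH05,BSJ}. A correction is needed at primes where the dual form has odd order; compare \cite[\S2]{BH18}. The main tool is a local decomposition according to the nearest root, a device familiar from Thue equations \cite{BS}.

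\subsubsection{}
For Theorem \ref{thm:all}, a large set of points contains many pairs that are congruent modulo some large prime, as in the larger sieve \cite{Gal}. The secant through such a pair meets $X$ in a third point. This point lies on a conic whose parameter has small height, and there the points can be counted sharply. Most of the work goes into bounding the number of pairs with the same third point.

\subsection{Organization of the article}
Section \ref{sec:prelim} contains two counting lemmas, and Section \ref{sec:dual} studies dual forms. Theorem \ref{thm:finite} is proved in Section \ref{sec:finite}. Theorem \ref{thm:all} and Corollary \ref{cor:dp4} are proved in Section \ref{sec:all}.

\section{Some preliminaries}\label{sec:prelim}
\subsection{Conventions}
\subsubsection{}
For a vector or polynomial, $|\cdot|_v$ is the largest absolute value of a coefficient, and $\ord_\p$ is the least order of a coefficient. We identify finite places with prime ideals, and $\varpi$ denotes a uniformizer. A point of height at most $T$, in a projective space of any dimension, has coordinates in $\OK$ of size $O_K(T^{1/d})$ at every infinite place.

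Implied constants may depend on $K$, and in Section \ref{sec:all} also on $X$. We write $a\sim A$ for $A/2<a\le A$, and $A\lesssim A'$ if $A\ll_\epsilon B^\epsilon A'$ for every $\epsilon>0$. For functions of $v$, we write $a_v\preceq b_v$ if $a_v\le c_vb_v$ with constants $c_v$ equal to $1$ for almost all $v$. We write $a_v\approx b_v$ if also $b_v\preceq a_v$. The index $v$ is often omitted. In Sections \ref{sec:prelim}--\ref{sec:finite}, $c_v=1$ at every finite place.

\subsubsection{}
An element $a\in K$ is \emph{moderate} if $H([1:a])\le B^{O(1)}$. A vector, form or point is moderate if it has moderate coefficients or coordinates. This property survives a bounded number of field operations.

A set $\Sigma$ of primes is moderate if $\prod_{\p\in\Sigma}N\p\le B^{O(1)}$. An example is the set of primes at which a nonzero moderate element is not a unit. For such $\Sigma$ we have $O(1)^{\#\Sigma}\lesssim1$. Moreover, there are $\lesssim1$ integral ideals of norm at most $B^{O(1)}$ composed of primes of $\Sigma$. Indeed, for any $\sigma>0$ their number is at most $B^{O(\sigma)}\prod_{\p\in\Sigma}(1-N\p^{-\sigma})^{-1}$.

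\subsection{Twisted heights}
Let $\gamma=(\gamma_v)$ with $\gamma_v\in\GL_2(K_v)$, equal to the identity for almost all $v$. Put
\[
H_\gamma(u)=\prod_v|\gamma_v^{-1}u|_v^{d_v}\quad(u\in\PP^1(K)),\qquad D_\gamma=\prod_v|\det\gamma_v|_v^{d_v}.
\]
\begin{lemm}\label{lem:twist}
There are $O(1+D_\gamma T^2)$ points with $H_\gamma(u)\le T$. Moreover, $K^2$ has a basis $b_1,b_2$ such that $H_\gamma(sb_1+tb_2)\gg H([s:t])\min_iH_\gamma(b_i)$ for all $[s:t]$.
\end{lemm}
\begin{proof}The adelic form of Minkowski's second theorem \cite[Theorem 3]{BV} gives a basis with $H_\gamma(b_1)H_\gamma(b_2)\ll D_\gamma^{-1}$. Put $A_1=(D_\gamma H_\gamma(b_2))^{-1}$ and $A_2=(D_\gamma H_\gamma(b_1))^{-1}$. Then $A_i\gg H_\gamma(b_i)$ and $A_1A_2\gg D_\gamma^{-1}$.

Cramer's rule gives $|\gamma_v^{-1}(sb_1+tb_2)|_v\ge\max(a_{1,v}|s|_v,a_{2,v}|t|_v)$, where $\prod_va_{i,v}^{d_v}\asymp A_i$. By the finiteness of the class number and the unit theorem, we may rescale the $b_i$ so that
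\[
H_\gamma(sb_1+tb_2)\gg\prod_{v\nmid\infty}\max(|s|_v,|t|_v)^{d_v}\prod_{v\mid\infty}\max(A_1^{1/d}|s|_v,A_2^{1/d}|t|_v)^{d_v}.
\]
The second assertion follows. If $H_\gamma(u)\le T$, we may take $s,t\in\OK$ of sizes $O((T/A_1)^{1/d})$ and $O((T/A_2)^{1/d})$. There are $O(T^2/(A_1A_2))$ such pairs with $st\ne0$.
\end{proof}
Taking $\gamma$ trivial gives $\#S(\PP^1;T)\ll T^2$ for $T\ge1$.

\subsection{Square values of a polynomial}
\begin{lemm}\label{lem:sieve}
Let $D$ be a moderate polynomial of degree at most $4$ which is not a square over $\Kb$. Let $\mathcal K$ be a nonempty finite set of nonzero moderate elements $k$ such that $D(k)$ is a square in $K$. If $\rho=\prod_v\max_{k\in\mathcal K}|k|_v^{d_v}\le B^{O(1)}$, then $\#\mathcal K\lesssim\rho^{1/2}$.
\end{lemm}
\begin{proof}
We use Gallagher's larger sieve \cite{Gal}. After a moderate rescaling, the $n$ elements of $\mathcal K$ are integers of size $O(\rho^{1/d})$. For $\p$ outside a moderate set $\Sigma$, the reduction of $D$ is not a constant times a square. By the Hasse bound, $\mathcal K$ then meets at most $\nu_\p=N\p/2+O(N\p^{1/2})$ residue classes. Taking the norm of $\prod_{k\ne k'}(k-k')$ gives
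\[
\sum_{N\p\le y,\ \p\notin\Sigma}\Big(\frac{n^2}{\nu_\p}-n\Big)\log N\p\le n^2(\log\rho+O(1)).
\]
The left side is at least $n^2(2\log y-O(\log\log 3B))-O(ny)$. For $y=B^\epsilon\rho^{1/2}$ and $B$ large we get $n\ll y$. For bounded $B$ the claim is trivial.
\end{proof}

\section{Geometry and arithmetic of dual forms}\label{sec:dual}
\subsection{A local decomposition}
Call $\phi=(\phi_0,\dots,\phi_n)$ \emph{admissible of degree $e$} if $n\le5$, $e\le4$, and the $\phi_i$ are moderate binary forms of degree $e$ with no common zero in $\PP^1(\Kb)$.
\begin{lemm}\label{lem:cover}
Let $\phi$ be admissible of degree $e\ge1$. Then $\PP^1(K)$ can be split into $\lesssim1$ classes, each with a family $\gamma=(\gamma_v)$ such that
\begin{equation}\label{eq:cover}
|\phi(u)|_v\approx|\phi\circ\gamma_v|_v\,|\gamma_v^{-1}u|_v^e
\end{equation}
for all $u$ in the class. The inequality $\preceq$ in \eqref{eq:cover} holds for every $u\in K^2$.
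\end{lemm}
\begin{proof}
The last assertion is the triangle inequality. Since the $\phi_i$ have no common zero, there are identities $u_j^{2e-1}=\sum_i\psi_{ij}\phi_i$ with moderate forms $\psi_{ij}$. Hence $|\phi(u)|_v\ge\rho_v|\phi|_v|u|_v^e$, where $\rho_v\le1$ and $\prod_v\rho_v^{-d_v}\le B^{O(1)}$, and where $\rho_v\in|K^\times|_v$ for finite $v$. At finite places with $\rho_v=1$, take $\gamma_v$ to be the identity.

At any other place we may suppose, by symmetry, that $u=(x,1)$ with $|x|\le1$. Among $0$ and the roots in $\overline{K_v}$ of the nonzero polynomials $\phi_i(T,1)$, let $\theta$ be one nearest to $x$. Put $\tau=\max(|x-\theta|,\rho_v)\le1$. Let $j\ge0$ be least with $|\varpi^j|\le\tau$, where $\varpi=1/2$ if $v$ is infinite. As a polynomial in $T$,
\begin{equation}\label{eq:disc}
|\phi(x+\varpi^jT,1)|\preceq|\phi(x,1)|.
\end{equation}
If $\tau=|x-\theta|$, this follows by factoring each $\phi_i$ into linear factors. If $\tau=\rho_v$, it holds because the nonconstant coefficients are $\preceq\rho_v|\phi|$.

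Classify $x$ by $(\theta,j)$, and fix $x_0$ in each class. For $x$ in the class we have $|x-x_0|\preceq|\varpi^j|$; at a finite place this uses $|x-x_0|<|\varpi^{j-1}|$. Put $\gamma_v(a,b)=(\varpi^ja+x_0b,b)$. Then $|\gamma_v^{-1}u|\approx1$, and \eqref{eq:disc} gives $|\phi\circ\gamma_v|\preceq|\phi(u)|$.

There are $O(1+\log\rho_v/\log|\varpi|)$ classes at $v$. By the divisor bound, the product of these numbers over the places considered is $\lesssim1$.
\end{proof}

\subsection{The dual form}
\subsubsection{}
Let $\phi$ be admissible of degree $2$. Its \emph{dual form} is the quadratic form
\[
\phi^\vee(\lambda)=\operatorname{disc}\Big(\sum_i\lambda_i\phi_i\Big).
\]
It is nonzero, since the $\phi_i$ have no common zero. For a nonzero form $\ba$, put
\[
H^*(\ba)=H(\ba)\prod_{\ord_\p\ba\text{ odd}}N\p .
\]
Thus $H^*$ is obtained from $H$ by rounding $|\ba|_\p$ up to an even power of $|\varpi|_\p$ at each finite place. It is unchanged when $\ba$ is multiplied by a nonzero square.
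\begin{prop}\label{prop:conic}
Let $\phi$ be admissible of degree $2$.
\begin{enumerate}
\item[(i)] The number of $u\in\PP^1(K)$ with $H(\phi(u))\le T$ is $\lesssim1+T/H^*(\phi^\vee)^{1/2}$.
\item[(ii)] $K^2$ can be split into $\lesssim1$ classes such that any $s,s'$ in one class satisfy
\[
|\phi(s'-s)|\preceq\max(|\phi(s)|,|\phi(s')|),\qquad|\det(s,s')|^2|\phi^\vee|\preceq|\phi(s)||\phi(s')|.
\]
\end{enumerate}
\end{prop}
\begin{proof}
Fix a class in Lemma \ref{lem:cover}. Since $(\phi\circ\gamma_v)^\vee=(\det\gamma_v)^2\phi^\vee$, we have
\begin{equation}\label{eq:dualloc}
|\phi^\vee|\preceq|\phi\circ\gamma_v|^2/|\det\gamma_v|^2.
\end{equation}
Together with \eqref{eq:cover}, this gives (ii).

At finite places the right side of \eqref{eq:dualloc} is an even power of $|\varpi|$. Hence $D_\gamma H^*(\phi^\vee)^{1/2}\ll A$, where $A=\prod_v|\phi\circ\gamma_v|_v^{d_v}$. The points of the class counted in (i) satisfy $H_\gamma(u)^2\ll T/A$, so Lemma \ref{lem:twist} gives (i).
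\end{proof}

\subsubsection{}
For a quadratic form $q$, write $\langle s,r\rangle=q(s+r)-q(s)-q(r)$. Let $q$ be a nondegenerate ternary form, and let $q^\vee$ be $-4$ times its adjugate form. If $q(r)=0$ and $r\ne0$, then
\begin{equation}\label{eq:param}
\phi(s)=q(s)r-\langle s,r\rangle s
\end{equation}
depends only on $s$ modulo $r$, and parametrizes the conic $q=0$. With respect to a basis $s_1,s_2$ of $K^3/Kr$,
\begin{equation}\label{eq:adj}
\phi^\vee=\det(s_1,s_2,r)^2q^\vee.
\end{equation}
Indeed, both sides behave alike under scalings and changes of coordinates. So it suffices to take $q=XZ-Y^2$ and $r=(1,0,0)$, where $\phi=-(Y^2,YZ,Z^2)$ and the identity is immediate.

\subsection{Residual pencils}\label{sec:pencil}
Let $X=V(F)$ be non-ruled. It contains at most $27$ lines \cite[\S9.2]{Dol}. It is not singular along a line, since otherwise the planes through that line would cut out a ruling.

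Let $L\subset X$ be a $K$-line, and choose coordinates with $L=V(x_0,x_1)$ and $F=x_0Q_0+x_1Q_1$. For $\mu=(\mu_0,\mu_1)$, put $Q_\mu=\mu_0Q_0+\mu_1Q_1$. Let $\Pi_\mu$ be the space of vectors $(\xi\mu,x_2,x_3)$. The residual conic $C_\mu$ is given in $\Pi_\mu$ by
\[
q_\mu(\xi,x_2,x_3)=Q_\mu(\xi\mu,x_2,x_3)=0.
\]
Its discriminant $\Delta(\mu)$ is a binary quintic, and we suppose that $\Delta\ne0$.

For a linear form $\lambda$ on $K^4$, put $\ba_\mu(\lambda)=q_\mu^\vee(\lambda|_{\Pi_\mu})$. We express $\lambda$ in the coordinates that define the height. The coefficients of $\ba_\mu$ are binary quartics in $\mu$. If $C_\mu$ is smooth and moderate, \eqref{eq:adj} and Proposition \ref{prop:conic} give
\begin{equation}\label{eq:oneconic}
\#S(C_\mu;T)\lesssim1+T/H^*(\ba_\mu)^{1/2}\qquad(T\le B^{O(1)}).
\end{equation}
\begin{lemm}\label{lem:gcd}
The greatest common divisor $h$ of the coefficients of $\ba_\mu$ is squarefree of degree at most $2$. If $X$ is smooth, $h$ is constant.
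\end{lemm}
\begin{proof}
Work over $\Kb$, and move a root of $h$ to $(1,0)$. Then $q_{(1,0)}=l^2$ for a linear form $l$, and $l\ne0$ because $X$ contains no plane. We have
\[
q_{(1,t)}=l^2+tq'+O(t^2),\qquad q'=\frac{\partial F}{\partial x_1}(\xi,0,x_2,x_3).
\]
On the plane $x_1=0$ we have $F=\xi l^2$. So $X$ is singular at every zero of $q'$ on the line $l=0$ in this plane, which proves the last assertion.

Since $X$ is not singular along that line, $q'$ does not vanish on it identically. Taking $l$ as a coordinate, we see that some $2\times2$ minor of $q_{(1,t)}$ has a simple zero at $t=0$. Hence the root of $h$ is simple. Also $t^2\mid\det q_{(1,t)}$. Thus $h^2\mid\Delta$, and $\deg h\le2$.
\end{proof}

\section{Rational points in finite collections of conics}\label{sec:finite}
\subsection{Distribution of dual heights}
\begin{prop}\label{prop:dist}
In the setting of \S\ref{sec:pencil}, suppose that $F$ and the coordinates are moderate. For $1\le W\le B^2$, the number of moderate $\mu\in\PP^1(K)$ with $\Delta(\mu)\ne0$ and $H^*(\ba_\mu)\le W$ is $\lesssim W^{1/2}$.
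\end{prop}
\begin{proof}
Write $\ba_\mu=h(\mu)A(\mu)$ and $m=\deg h$. The coefficient vector of $A$ is admissible of degree $4-m$; the bound $n\le5$ can be met by keeping only a basis of its coefficients, which does not increase $H(A(\mu))$. Let $\dd(\mu)$ be the product of the primes at which $\ba_\mu$ has odd order. Then $H(A(\mu))N\dd(\mu)\le H^*(\ba_\mu)$.

\textbf{I. Change of parameter.} Fix a class of Lemma \ref{lem:cover} for $A$, and put $A_0=\prod_v|A\circ\gamma_v|_v^{d_v}$. Take the basis $b_1,b_2$ of Lemma \ref{lem:twist}. We have $A_0H_\gamma(b_i)^{4-m}\gg H(A(b_i))\ge1$. So in the coordinates $\mu=(s,t)$ given by this basis,
\[
H(\mu)^{4-m}\ll H(A(\mu))\qquad\text{on the class.}
\]
We may assume that the class contains three of the points being counted. They are moderate in both coordinate systems, so the change of parameter is moderate, up to a scalar.

Multiply $h$ by $2-m$ of the coordinates $s,t$ to obtain a squarefree quadratic form $h'$, and discard its zeros. There is a moderate set $\Sigma$ outside which $2$ is a unit, $h'$ is primitive, and $\ord_\p\ba_\mu=\ord_\p h(\mu)+(4-m)\ord_\p\mu$. Let $\dd'$ be the product of the primes outside $\Sigma$ at which $h'(\mu)$ has odd order. Each of them divides $\dd(\mu)$ or one of the $2-m$ added coordinates, taken relative to the ideal $(s,t)$. Therefore $N\dd'\le N\dd(\mu)H(\mu)^{2-m}$, and
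\[
H(\mu)^2N\dd'\ll W.
\]

\textbf{II. Counting with $\dd'$ fixed.} Suppose that $H(\mu)\sim T$ and $N\dd'\sim D$. Given $\dd'$, there are $\ll2^{\#\Sigma}\lesssim1$ possible classes of $h'(\mu)$ modulo squares. Fix one, and a moderate $\mu'$ in it, and put $c=h'(\mu')$. Using the polar form of $h'$, define
\[
\phi(w)=h'(w)\mu'-\langle\mu',w\rangle w .
\]
If $h'(\mu)=c$, then $\phi(\mu'\mp\mu)=\pm h'(\mu'\mp\mu)\mu$, and the two values $h'(\mu'\mp\mu)$ add up to $4c$. So every point of the square class lies in the image of $\phi$.

A computation in an orthogonal basis shows that $\phi$ is admissible, with $\phi^\vee(\lambda)=4c\,h'(\lambda_1,-\lambda_0)$. Hence $H^*(\phi^\vee)\ge N\dd'$. By Proposition \ref{prop:conic}, each $\dd'$ contributes $\lesssim1+T/D^{1/2}$ points.

Summing over $\dd'$ and comparing with the trivial bound, we get
\[
\lesssim\min(T^2,\ D+TD^{1/2})\ll TD^{1/2}\ll W^{1/2}.
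\]
It remains to sum over dyadic $T$ and $D$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:finite}}
Conics with at most six points of height at most $B$ contribute at most $6\#\mathcal C$, so we discard them. Each remaining conic is determined by five moderate points, and so has an admissible parametrization. If at most four conics remain, Proposition \ref{prop:conic} bounds their contribution by $\lesssim B$.

Otherwise, choose seven points of height at most $B$ on each of five conics. A cubic form vanishing at these points vanishes on a curve of degree $10$ in $X$, and so is proportional to $F$. Hence $F$ may be taken moderate. The residual line and the parameter $\mu$ of each remaining conic are then moderate too.

There are at most $27$ pencils. In each of them we apply \eqref{eq:oneconic}. The conics with $H^*(\ba_\mu)>B^2$ contribute $\lesssim\#\mathcal C$. By Proposition \ref{prop:dist}, those with $H^*(\ba_\mu)\sim W\le B^2$ contribute $\lesssim W^{1/2}(1+BW^{-1/2})\ll B$. Summing over dyadic $W$ completes the proof.\qed

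\begin{rema}\label{rem:opt}
Let $X$ be smooth, with a $K$-line $L$. Every point of $L$ lies on a residual conic, and each conic meets $L$ in at most two points. So, for $N$ up to a constant times $B^2$, there are $N$ smooth conics carrying at least $N$ points of $S(X;B)$. One fixed conic with a rational point already carries $\gg B$ of them. Both terms in Theorem \ref{thm:finite} are therefore needed.

This fixed conic lies in every hypersurface of degree $o(B)$ containing $S(X;B)$. Hence no choice of auxiliary hypersurface lowers the exponent in Corollary \ref{cor:aux}.
\end{rema}

\section{A bound for the contribution of all conics}\label{sec:all}
In this section $X$ is smooth and fixed, and constants may depend on $X$. We use the coordinates of \S\ref{sec:pencil}, and put $u(x)=(x_0,x_1)$. Lemma \ref{lem:gcd} gives
\begin{equation}\label{eq:mu4}
|\ba_\mu|\approx|\mu|^4.
\end{equation}

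\subsection{Contraction of the line}
Put $G_0=Q_0-x_1x_4$ and $G_1=Q_1+x_0x_4$. Then $Y=V(G_0,G_1)\subset\PP^4$ is the smooth quartic del Pezzo surface obtained by contracting $L$ to $O=[0:0:0:0:1]$. The inverse map is the projection from $O$. The $16$ lines of $Y$ avoid $O$, and they project onto the lines of $X$ disjoint from $L$. We call a prime \emph{good} if it is odd, if this configuration has good reduction there, and if the constants $c_v$ used below equal $1$ there.

Let $P=[x]\in U(K)$, and let $\widetilde P=[\widetilde x]$ be its lift to $Y$, with $\widetilde x=(x,x_4)$. Put
\[
z_v=|u(x)|_v/|x|_v\le1,\qquad Z(P)=\prod_vz_v^{-d_v}=H(P)/H(u(x)).
\]
The \emph{type} of $P$ is the family $(z_v)$, with the archimedean entries rounded up to powers of $2$. Let $\z$ be the product of the good primes with $z_v<1$, so that $N\z\le Z(P)$. Among points of height at most $B$, each $\z$ belongs to $\lesssim1$ types.

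\begin{lemm}\label{lem:local}
We have $H(\widetilde P)\asymp H(P)Z(P)$. If $P\ne P'$ have the same type and $\bp=\widetilde x\wedge\widetilde x'=(p_{ij})$, then
\[
|\bp|\preceq z\,|\widetilde x||\widetilde x'|,\qquad|p_{ij}|\preceq z^{w_i+w_j-1}|\bp|,\quad\text{where }(w_0,\dots,w_4)=(2,2,1,1,0).
\]
\end{lemm}
\begin{proof}
As $X$ is smooth along $L$, the forms $x_0,x_1,Q_0,Q_1$ have no common zero. So $|x|^2\approx\max(|u(x)||x|,|Q_0(x)|,|Q_1(x)|)=|u(x)||\widetilde x|$. Hence $|\widetilde x|\approx|x|/z$, which gives the first assertion.

The other two are trivial unless $z$ is so small that $x_4$ is the largest coordinate. In that case, scale so that $x_4=x_4'=1$. Then $|x|\approx z$, $|u(x)|\approx z^2$ and $u(x)=(-Q_1(x),Q_0(x))$, and likewise for $x'$. Thus $|u(x'-x)|\preceq z|x'-x|$. Since $\bp=\widetilde x\wedge(x'-x,0)$ and $|\bp|\approx|x'-x|\preceq z$, the estimates follow.
\end{proof}

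\subsection{Secants}
A \emph{secant} is a pair of distinct points $P,P'\in U(K)$, of the same type and of height $\sim B$, such that the line $PP'$ meets $X$ in a third point $R\in U(K)$ different from $P$ and $P'$. Let $\ell$ be the line $\widetilde P\widetilde P'$, and let $H(\ell)=H(\bp)$. The line $\ell$ determines the pair.

We have $G_i(b\widetilde x+b'\widetilde x')=bb'\beta_i$, with $(\beta_0,\beta_1)\ne0$. Put $\mu=(\beta_1,-\beta_0)$ and $\eta=\mu_0x_1-\mu_1x_0$. Then $\ell$ lies on the quadric
\[
\mu_0G_0+\mu_1G_1=Q_\mu-x_4\eta=0.
\]
On $\ell$ we have $F=x_0G_0+x_1G_1=bb'\eta$. So $\eta$ vanishes at $R$, and $R\in C_\mu$. In particular $C_\mu$ is smooth, and $R$ determines $[\mu]$. Put
\[
g_v=\frac{|(\beta_0,\beta_1)|_v|\widetilde x|_v|\widetilde x'|_v}{|\bp|_v^2},\qquad
\Gamma=\prod_vg_v^{-d_v}=\frac{H(\ell)^2}{H(\mu)H(\widetilde P)H(\widetilde P')}.
\]
By Gauss's lemma, $g_v\approx\max_i\|G_i|_\ell\|_v$, where we take the supremum norm on the unit ball of $\ell$. The conditions $G_i|_\ell=0$ define the reduced scheme of the $16$ lines in the Grassmannian. So $g_v$ is $\approx$ the $v$-adic distance from $\ell$ to the nearest line of $Y$; see \cite[\S2]{Sil}. In particular $\Gamma\gg1$.

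\subsection{Secants with a given third point}
Fix a type and the point $R$. Fix moderate vectors $r$ and $\mu$ representing $R$ and its conic, and let $\langle\ ,\ \rangle$ be the polar form of $Q_\mu$.

For each secant, choose a moderate vector $a\in K^4$ on the line $PP'$ with $\eta(a)=1$. It is unique modulo $r$. The line $\ell$ is spanned by $(a,Q_\mu(a))$ and $(r,\langle a,r\rangle)$, and we rescale $\bp$ to be the exterior product of these two vectors. Up to sign, the coordinates of $\bp$ are those of
\[
a\wedge r\qquad\text{and}\qquad\phi(a)=Q_\mu(a)r-\langle a,r\rangle a.
\]
The restriction of $\phi$ to $\Pi_\mu/Kr$ is the parametrization \eqref{eq:param} of $C_\mu$. Contracting $a\wedge r$ with $\eta$ gives $r$. So Lemma \ref{lem:local} yields
\begin{equation}\label{eq:sizes}
|a\wedge r|,\ |u(\phi(a))|\preceq z|\bp|,\qquad|r|\preceq z^2|\mu||\bp|,\qquad|u(r)|\preceq z^3|\mu||\bp|.
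\end{equation}
Also, $p_{01}$ is the same for all these secants, and $|u(r)|=|\mu||p_{01}|$.

Choose a moderate $\vartheta\in K$ that has order $-1$ at the primes dividing $\z$, is integral at the other primes, and is $O(1)$ at the infinite places. For $x\in K^4$, put $x^\sharp=(x,\vartheta u(x))\in K^6$.

\begin{lemm}\label{lem:classes}
The secants with given type and given $R$ fall into $\lesssim1$ classes. In each class, $|\bp|_v$ and $g_v$ are constant up to $\approx$. If $a,a'$ belong to two secants of one class, and $R'=[\phi(a'-a)]\in C_\mu(K)$, then:
\begin{enumerate}
\item[(i)] $|\phi(a'-a)|\preceq g^2|\bp|$;
\item[(ii)] $g=1$ and $|\phi(a'-a)|\le|\varpi|^2|\bp|$ at each $\p\mid\z$ at which $C_\mu$ has good reduction and $R'$ does not reduce to a point of $L$;
\item[(iii)] $|a\wedge a'\wedge r|\preceq|\bp|/|\mu|$.
\end{enumerate}
\end{lemm}
\begin{proof}
\textbf{I. The classes.} Let $\Sigma$ consist of the primes that are not good, that divide $\z$, or modulo which $R$ lies on a line of $X$. This set is moderate because $R\in U$.

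Consider a prime outside $\Sigma$. The reduction of $\ell$ is not a line of $Y$, since its projection would be a line of $X$ through $R$. So $g=1$, and the reduction of $\ell$ meets $Y$ only at $\widetilde P$ and $\widetilde P'$. It therefore avoids $O$. Its projection meets $X$ only at $P,P',R$, and so avoids $L$. Hence $|\bp|=|p_{01}|=|r|/|\mu|$.

Consequently there are $\lesssim1$ possibilities for the families $(g_v)$ and $(|\bp|_v)$, with the archimedean entries taken up to a factor $2$. We fix these families. At each infinite place and each prime of $\Sigma$, we also fix a line of $Y$ nearest to $\ell$.

Let $e$ run over those of the vectors $(0,1/\mu_0,0,0)$ and $(-1/\mu_1,0,0,0)$ that are defined. Then $\eta(e)=1$, so $a-e\in\Pi_\mu$. For each $e$, we finally fix the class of $a-e$ given by Proposition \ref{prop:conic}(ii) for $\phi^\sharp$ on $\Pi_\mu/Kr$.

\textbf{II. A first estimate.} At a given place, choose $e$ with $|e|=1/|\mu|$. We have
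\[
\phi(a-e)-\phi(a)=\phi(e)-\big(\langle a,e\rangle r-\langle r,e\rangle a\big)+\langle a,r\rangle e.
\]
The three terms on the right are $\preceq|r|/|\mu|$, $\preceq|a\wedge r|$ and $\preceq|u(\phi(a))|$ respectively. For the last one we use $\langle a,r\rangle=-\eta(\phi(a))$. By \eqref{eq:sizes}, all three are $\preceq z|\bp|$.

It follows that $|\phi(a-e)^\sharp|\preceq|\bp|$, and that $|\phi(a-e)|=|\bp|$ at primes dividing $\z$. Proposition \ref{prop:conic}(ii) now gives
\begin{equation}\label{eq:diff}
|\phi(a'-a)^\sharp|\preceq|\bp|.
\end{equation}

\textbf{III. Proof of (i).} By \eqref{eq:diff} we may assume that $g$ is small. Then both lines $\ell,\ell'$ are within $\preceq g$ of the same line of $Y$. That line has $p_{01}\ne0$, as its projection is disjoint from $L$. So $|p_{01}|\approx|\bp|$, and $|r|\succeq|\mu||\bp|$.

The two Pl\"ucker vectors have the same $p_{01}$, so they differ by $\preceq g|\bp|$. In particular $|(a'-a)\wedge r|\preceq g|\bp|$. Choose $s\equiv a'-a$ modulo $r$ with $|s||r|\le|s\wedge r|$. Then
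\[
|\phi(s)|\preceq|\mu||s|^2|r|\preceq|\mu|g^2|\bp|^2/|r|\preceq g^2|\bp|.
\]

\textbf{IV. Proof of (ii).} The reduction of $\ell$ passes through $O$, so it is not a line of $Y$, and $g=1$. Since $R'$ does not reduce to a point of $L$, \eqref{eq:diff} gives $|\phi(a'-a)|=|u(\phi(a'-a))|\le|\varpi||\bp|$.

By good reduction, and after a linear change of parameter, $\phi|_{\Pi_\mu}$ is a scalar multiple of an integral parametrization whose reduction has no base point. So its nonzero values have orders of the same parity. One of these values, $\phi(a-e)$, has norm $|\bp|$. This proves (ii).

\textbf{V. Proof of (iii).} Put $s=a-e$ and $s'=a'-e$. Then
\[
a\wedge a'\wedge r=e\wedge(a'-a)\wedge r+s\wedge s'\wedge r.
\]
The first term is $\preceq|\bp|/|\mu|$. The second has norm $|\mu||\det(s,s',r)|$, where the determinant is taken in the coordinates $(\xi,x_2,x_3)$. By \eqref{eq:adj}, \eqref{eq:mu4} and Proposition \ref{prop:conic}(ii), we have $|\det(s,s',r)|^2|\mu|^4\preceq|\bp|^2$.
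\end{proof}

Fix a secant $a$ in one class, and a point $R'\in C_\mu(K)$. Let $\z_1$ be the product of the primes in Lemma \ref{lem:classes}(ii).
\begin{lemm}\label{lem:mult}
The number of other secants $a'$ in the class with $[\phi(a'-a)]=R'$ is $\lesssim\rho^{1/2}$, and it is zero unless $\rho\gg1$. Here we may always take
\[
\rho=\Big(\frac{H(\ell)}{\Gamma^2H(R')}\Big)^{1/2}\frac1{N\z_1}.
\]
If $R'$ lies on a line of $X$ disjoint from $L$, we may also take $\rho=H(\ell)/H(\mu)^2$.
\end{lemm}
\begin{proof}
Modulo $r$, these secants have the form $a'=a+ks$, with a fixed moderate $s\in\Pi_\mu$ and with $k\ne0$. Let $E$ be the plane spanned by $a,s,r$. It contains no line of $X$, because such a line would meet $PP'$ in one of $P,P',R$.

So $F(a+ks+tr)$ is absolutely irreducible. It has degree $2$ in $t$, as $R$ is a simple intersection point of $PP'$ with $X$. Its discriminant $D(k)$ is therefore not a square over $\Kb$. For each of our secants, $D(k)$ is a square in $K$.

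We apply Lemma \ref{lem:sieve}. Since $\phi(ks)=k^2\phi(s)$, parts (i) and (ii) of Lemma \ref{lem:classes} give $\prod_v\max_k|k|_v^{d_v}\ll\rho$ for the first value of $\rho$. Part (iii) bounds the same product by $O(H(\ell)/(H(\mu)H(E)))$.

If $R'$ lies on a line $L'$ disjoint from $L$, then $R'=E\cap L'=\Pi_\mu\cap L'$. So $H(E)\gg H(R')\asymp H(\mu)$, which gives the second value.
\end{proof}

\subsection{Counting secants}
\begin{prop}\label{prop:secants}
Let $\alpha\ge1$, and suppose that $\#S(U;T)\ll_\epsilon T^{\alpha+\epsilon}$ for all $T\ge1$ and $\epsilon>0$. Let $Z^2\le J\le B^{O(1)}$. The number of secants with $Z(P)\sim Z$, $N\z\sim Z_0$ and $H(\ell)\ll B^2Z/J$ is
\[
\lesssim\frac Z{Z_0}\bigg(\frac{B^4}{ZJ^3}+\frac{B^3}{(ZJ^3)^{1/2}}+B^2+\Big(\frac{B^2}{J^2}\Big)^{1-\frac1{2\alpha}}\Big(\frac{B^2}{ZJ}\Big)^{5/4}\bigg).
\]
\end{prop}
\begin{proof}
Let $\delta(\mu)$ be the discriminant of $Q_\mu|_L$. This binary quadratic form has distinct roots, because $Q_0|_L$ and $Q_1|_L$ have no common zero. Let $\ff$ be the product of the primes $\p\mid\z$ with $\p\mid\Delta(\mu)$ and $\p^2\mid\delta(\mu)$, where $\mu$ is scaled to be primitive at $\p$.

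We may restrict to dyadic ranges $H(\mu)\sim M$, $H(\ell)\sim\Lambda$ and $N\ff\sim f$. Then $1\ll\Gamma\asymp\Lambda^2/(MB^2Z^2)$. Since $Z_0\ll Z$, this gives
\begin{equation}\label{eq:ranges}
\Lambda\ll B^2Z/J,\qquad M\ll B^2/J^2,\qquad\Lambda/M\gg JZ\gg Z^2Z_0.
\end{equation}

\textbf{I. Conics and types.} We have $f\ll M$. This is clear if $\delta(\mu)\ne0$. For the at most two other $\mu$, it follows from $\ff\mid\Delta(\mu)\ne0$.

Given $\ff$, the point $\mu$ lies in one of $\lesssim1$ classes modulo $\ff^2$. By Lemma \ref{lem:twist}, each class contains $O(1+M^2/f^2)$ points. Summing over $\ff$, we find $\lesssim M^2/f$ values of $\mu$. Each $\mu$ allows $\lesssim1$ ideals $\ff$, and hence $\lesssim Z_0/f$ types.

\textbf{II. Third points.} Fix $\mu$ and the type. By \eqref{eq:sizes}, $H(r^\sharp)\ll M\Lambda/Z^2$. Take a moderate parametrization $\phi$ of $C_\mu$. Up to a square factor, the dual form of $\phi^\sharp$ is $q_\mu^\vee$, evaluated at
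\[
\big(\mu_0\lambda_0+\mu_1\lambda_1+\vartheta(\mu_0\lambda_4+\mu_1\lambda_5),\ \lambda_2,\ \lambda_3\big).
\]
Its coefficients include those of $\ba_\mu$.

Let $\p$ divide $\z$ but not $\ff$, with $\mu$ primitive at $\p$. Then this form has negative order at $\p$. Indeed, either $\delta(\mu)$, the coefficient of the square of the first variable in $q_\mu^\vee$, has order at most $1$, or $q^\vee_\mu$ is nondegenerate modulo $\p$. After rounding to an even order, such a prime contributes a factor of at least $N\p^2$ to $H^*$. With \eqref{eq:mu4} we get $H^*\gg M^4(Z_0/f)^2$.

By Proposition \ref{prop:conic}(i) and \eqref{eq:ranges}, the number of points $R$ is
\[
\lesssim n:=\frac{\Lambda f}{MZ^2Z_0}.
\]
So the number of pairs (type, $R$) is $\lesssim(M^2/f)(Z_0/f)n\ll M\Lambda/Z^2$. Choose one secant in each class of Lemma \ref{lem:classes}. The chosen secants number $\lesssim M\Lambda/Z^2\ll B^4/(ZJ^3)$. We count the others by Lemma \ref{lem:mult}, according to the position of $R'$.

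\textbf{III. Points $R'$ on lines.} Since $C_\mu$ is smooth, a line through $R'$ is either $L$ or disjoint from $L$, unless $R'\in L$.

Each $C_\mu$ has at most $16$ points on the lines disjoint from $L$. They contribute $\lesssim(M\Lambda/Z^2)(\Lambda^{1/2}/M)=\Lambda^{3/2}/Z^2$.

If $R'\in L$, then $M\asymp H(R')^2$, because $\mu$ is the image of $R'$ under a morphism of degree $2$. So there are $O(M)$ such points. They contribute $\lesssim M(Z_0/f)n\Lambda^{1/4}=\Lambda^{5/4}/Z^2$.

Both quantities are $\ll B^3(ZJ^3)^{-1/2}$.

\textbf{IV. Points $R'\in U$.} Suppose that $H(R')\sim T$, and put $\rho_0=(\Lambda/(\Gamma^2T))^{1/2}$. We may assume that $\rho_0\gg1$.

The primes of $\z$ not dividing $\z_1$ lie in a moderate set determined by $R'$. So $R'$ and $\z_1$ determine the type up to $\lesssim1$ choices. Moreover $N\z_1\ll\min(\rho_0,Z/f)$, as $\z_1$ is prime to $\ff$. Each $R'$ therefore contributes
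\[
\lesssim n\sum_{\z_1}(\rho_0/N\z_1)^{1/2}\ll n\min\big(\rho_0,\ (\rho_0Z/f)^{1/2}\big).
\]

If $T\ge M^2$, then \eqref{eq:oneconic}, \eqref{eq:mu4} and Step I give $\lesssim T/f$ points $R'$. Since $T\rho_0\ll\Lambda/\Gamma^2$, their contribution is
\[
\lesssim\frac{\Lambda}{\Gamma^2}\cdot\frac{\Lambda}{MZ^2Z_0}\asymp\frac{B^2}{\Gamma Z_0}\ll B^2.
\]

If $T<M^2$, we also use the hypothesis on $\alpha$. The number of points $R'$ is then
\[
\lesssim\min(M^2/f,T^\alpha)\le(M^2/f)^{1-\frac1{4\alpha}}T^{1/4}.
\]
Multiply this by $n(\rho_0Z/f)^{1/2}$. The factor $T$ cancels and the exponent of $f$ is negative. We obtain
\[
\lesssim\frac Z{Z_0}M^{1-\frac1{2\alpha}}\Big(\frac\Lambda{Z^2}\Big)^{5/4}.
\]
By \eqref{eq:ranges}, this is bounded by the last term in the statement.
\end{proof}

\subsection{Proof of Theorem \ref{thm:all}}
Let $\alpha$ be the infimum of the exponents $\alpha'$ with $\#S(U;B)\ll B^{\alpha'}$, and suppose that $\alpha>10/7$. Along a sequence $B\to\infty$, there is a set $S\subset U(K)$ of $B^{\alpha+o(1)}$ points with $H(P)\sim B$, $Z(P)\sim Z$ and $N\z\sim Z_0$. We may assume that $Z=B^{\beta+o(1)}$ for a fixed $\beta\ge0$.

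\textbf{I. Thinning the set.} For each line $L'$ of $X$ in turn, keep one point of $S$ on each plane through $L'$ that meets $S$.

If $L'$ is defined over $K$, the points of $S$ on such a plane lie on a smooth $K$-conic. By Theorem \ref{thm:finite}, and since $\alpha>1$, there remain $B^{\alpha+o(1)}$ points.

If $L'$ is not defined over $K$, such a plane contains at most three points of $S$. Otherwise it would be spanned by rational points. It would then contain a conjugate of $L'$, and would meet $X$ only in lines.

We may thus assume that no two points of $S$ are coplanar with a line of $X$. In particular the points $[u(x)]$ are distinct. They have height $O(B/Z)$, so
\begin{equation}\label{eq:beta}
\beta\le1-\alpha/2<2/7<\alpha/5.
\end{equation}

\textbf{II. Producing secants.} Let $\mathfrak q$ be a prime with $N\mathfrak q\sim J$. Divide $S$ into cells according to the type of $P$ and the reduction of $\widetilde P$ modulo $\mathfrak q$. There are at most $B^{o(1)}Z_0J^2$ cells. Choose $J=B^{(\alpha-\beta)/2+o(1)}$ so that this is $o(\#S)$. By \eqref{eq:beta}, $J\ge Z^2$ for large $B$. Then $\mathfrak q$ is good and divides none of the ideals $\z$.

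Two points of $U$ have distinct tangent planes, and the line common to these planes contains at most three points of $U$. So, by Cauchy's inequality, a cell with $m$ points contains only $O(m^{3/2})$ pairs in which one point lies in the tangent plane at the other. By Step I, every other pair in the cell is a secant. By Cauchy's inequality again, the cells contain at least $B^{2\alpha+o(1)}/(Z_0J^2)$ secants.

For each of them, Lemma \ref{lem:local} and the congruence give $H(\ell)\ll B^2Z/J$. Since $H(\ell)\ge1$, one secant arises from only $O(1)$ primes $\mathfrak q$. Summing over the $\gg J/\log B$ primes, we obtain at least
\[
\frac Z{Z_0}B^{\kappa+o(1)}\quad\text{secants},\qquad\kappa=\frac{3\alpha-\beta}2 .
\]
Note that $ZJ^3=B^{\kappa+o(1)}$. By \eqref{eq:beta}, $\kappa\ge7\alpha/4-1/2>2$.

\textbf{III. Comparison.} The four terms in Proposition \ref{prop:secants} have exponents
\[
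4-\kappa,\qquad3-\frac\kappa2,\qquad2,\qquad\kappa'=\Big(1-\frac1{2\alpha}\Big)(2-\alpha+\beta)+\frac54\Big(2-\frac{\alpha+\beta}2\Big).
\]
The first three are smaller than $\kappa$. The difference $\kappa'-\kappa$ increases with $\beta$, so \eqref{eq:beta} gives
\[
\kappa'-\kappa\le\frac{49}8-\frac{57\alpha}{16}-\frac3{2\alpha}.
\]
The right side decreases for $\alpha\ge1$, and it equals $-1/70$ at $\alpha=10/7$. So $\kappa'<\kappa$ as well. Proposition \ref{prop:secants} therefore contradicts Step II, and we conclude that $\alpha\le10/7$.\qed

\subsection{Proof of Corollary \ref{cor:dp4}}
We may assume that $Y$ has a rational point $O$ outside its lines. Projection from $O$ identifies the blow-up of $Y$ at $O$ with a smooth cubic surface $X$ containing a $K$-line. It increases heights by at most a constant factor. The lines of $X$ come from $O$, from the $16$ lines of $Y$, and from the ten conics through $O$. These conics carry $O(B)$ points of height at most $B$. Theorem \ref{thm:all} bounds the remaining points outside the lines.\qed

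\begin{thebibliography}{99}
\bibitem{BM} V. V. Batyrev and Yu. I. Manin, Sur le nombre des points rationnels de hauteur born\'e des vari\'et\'es alg\'ebriques, \emph{Math. Ann.} \textbf{286} (1990), 27--43.
\bibitem{BS} E. Bombieri and W. M. Schmidt, On Thue's equation, \emph{Invent. Math.} \textbf{88} (1987), 69--81.
\bibitem{BV} E. Bombieri and J. Vaaler, On Siegel's lemma, \emph{Invent. Math.} \textbf{73} (1983), 11--32.
\bibitem{Bro} N. Broberg, Rational points on cubic surfaces, in \emph{Rational points on algebraic varieties}, Progr. Math. 199, Birkh\"auser, 2001, 13--35.
\bibitem{BH05} T. D. Browning and D. R. Heath-Brown, Counting rational points on hypersurfaces, \emph{J. reine angew. Math.} \textbf{584} (2005), 83--115.
\bibitem{BH18} T. D. Browning and D. R. Heath-Brown, Counting rational points on quadric surfaces, \emph{Discrete Anal.} (2018), no. 15.
\bibitem{BSJ} T. D. Browning and M. Swarbrick Jones, Counting rational points on del Pezzo surfaces with a conic bundle structure, arXiv:1311.1665.
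\bibitem{Dol} I. V. Dolgachev, \emph{Classical algebraic geometry}, Cambridge Univ. Press, 2012.
\bibitem{Gal} P. X. Gallagher, A larger sieve, \emph{Acta Arith.} \textbf{18} (1971), 77--81.
\bibitem{GH} J. Glas and L. Hochfilzer, Rational points on del Pezzo surfaces of low degree, arXiv:2401.04759.
\bibitem{HB97} D. R. Heath-Brown, The density of rational points on cubic surfaces, \emph{Acta Arith.} \textbf{79} (1997), 17--30.
\bibitem{HB98} D. R. Heath-Brown, Counting rational points on cubic surfaces, \emph{Ast\'erisque} \textbf{251} (1998), 13--30.
\bibitem{HL} J. Huang and C. Liu, The dimension growth conjecture in degree three, arXiv:2612.12301.
\bibitem{Liu} C. Liu, Conics and rational points of bounded height on cubic surfaces, arXiv:2601.10895.
\bibitem{Sal08} P. Salberger, Rational points of bounded height on projective surfaces, \emph{Math. Z.} \textbf{258} (2008), 805--826.
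\bibitem{Sal15} P. Salberger, Uniform bounds for rational points on cubic hypersurfaces, in \emph{Arithmetic and geometry}, London Math. Soc. Lecture Note Ser. 420, 2015, 401--421.
\bibitem{Sal23} P. Salberger, Counting rational points on projective varieties, \emph{Proc. Lond. Math. Soc.} \textbf{126} (2023), 1092--1133.
\bibitem{Sil} J. H. Silverman, Arithmetic distance functions and height functions in Diophantine geometry, \emph{Math. Ann.} \textbf{279} (1987), 193--216.
\end{thebibliography}
\end{document}
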